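\documentclass[12pt]{article}
\usepackage[width=16cm,height=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}[section]
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Inv}{\mathrm{Inv}}
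\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Autbr}{\mathrm{Aut}^{\mathrm{br}}}
\newcommand{\Fer}{\mathrm{Fer}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\String}{\mathrm{String}}
\newcommand{\OO}{\mathrm O}
\newcommand{\U}{\mathrm U}

\title{String groups from automorphisms of conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We compute the homotopy groups of the group of locality preserving automorphisms of an arbitrary completely rational conformal net. In degrees $0$ to $3$ they are the group of braided autoequivalences of the representation category, the group of invertible representations, $0$, and $\Z$; all others vanish. For a holomorphic net the group is therefore a $K(\Z,3)$. For the net of $n\geq 5$ free fermions it is the third Postnikov truncation of $\OO(n)$. It follows that a string structure on a vector bundle is the same as a trivialization of the associated bundle of free fermion nets.
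\end{abstract}

\tableofcontents

\section{Introduction}

Stolz and Teichner \cite{ST} and Baez, Crans, Stevenson and Schreiber \cite{BCSS} showed that the string group, the 3-connected cover of a compact, simple, simply connected Lie group $G$, can be built from the basic central extension of the loop group. Ludewig and Waldorf \cite{LW} isolated the property responsible for this: lifts of loops with disjoint supports commute. This is the locality axiom of the conformal net of the loop group. Their string 2-group was subsequently represented on a single local von Neumann algebra \cite{KLW}.

These constructions present the string group as an extension of $G$. Homotopically it is also the fibre of a map $G\to K(\Z,3)$, and one would like this map to be an action of $G$ on an object whose symmetry group is a $K(\Z,3)$. String structures would then be trivializations of an associated bundle, and $H^4(-,\Z)$ would acquire the meaning that Dixmier and Douady \cite{DD} gave to $H^3(-,\Z)$. Douglas and Henriques \cite{DH1,DH2} proposed that the right object is a whole conformal net, regarded as an object of a 3-category whose morphisms are defects.

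In this paper we show that ordinary automorphisms suffice, provided they are allowed to move observables by a bounded distance. Let $\A$ be a conformal net, restricted to the real line. An automorphism $\alpha$ of the algebra $\bigcup_I\A(I)$ is \emph{locality preserving} if there is an $r$ such that
\[
\alpha(\A(a,b))\subseteq\A(a-r,b+r)\qquad\text{for all }a<b.
\]
These automorphisms form a topological group $\Q(\A)$, see Section~\ref{sec:group}. Our main result is the following (Theorem~\ref{thm:homotopy} and Proposition~\ref{prop:groupoid}).

\begin{maintheorem}\label{main:homotopy}
Let $\A$ be a completely rational conformal net with representation category $\C$. Then
\[
\pi_0\Q(\A)\cong\Autbr(\C),\qquad \pi_1\Q(\A)\cong\Inv(\C),\qquad \pi_3\Q(\A)\cong\Z,
\]
and all other homotopy groups vanish. The fundamental groupoid of $\Q(\A)$ is equivalent to the 2-group of braided autoequivalences of $\C$.
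\end{maintheorem}

Here $\Autbr(\C)$ and $\Inv(\C)$ are the groups of isomorphism classes of braided autoequivalences and of invertible objects. The net is not stabilized in any way. A net is \emph{holomorphic} if it is completely rational and $\C$ is trivial; examples are the $E_8$ net and the moonshine net. For these we obtain a Dixmier--Douady theorem in degree four.

\begin{maincorollary}\label{main:DD}
If $\A$ is holomorphic, then $\Q(\A)$ is a $K(\Z,3)$. Bundles with fibre $\A$ and structure group $\Q(\A)$ over a CW complex $X$ are classified by $H^4(X,\Z)$.
\end{maincorollary}

Next we consider the net $\A_{G,k}$ of the loop group at level $k$, on which the adjoint group $\overline G=G/Z(G)$ acts. The crossed module of \cite{LW} lets us compute the effect of this action on homotopy groups, see Theorem~\ref{thm:loop}.

\begin{maintheorem}\label{main:loop}
The homomorphism $\overline G\to\Q(\A_{G,k})$ is multiplication by $\pm k$ on $\pi_3$. It is an isomorphism on $\pi_1$ unless $(G,k)=(E_8,2)$. For $k=1$, the identity component of $\Q(\A_{G,1})$ is the third Postnikov truncation of $\overline G$, and the homotopy fibre of the homomorphism is the string group.
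\end{maintheorem}

For the net $\Fer(n)$ of $n$ real free fermions, the group of even locality preserving automorphisms sees orientations and spin structures as well (Theorem~\ref{thm:fermion} and Corollary~\ref{cor:string}).

\begin{maintheorem}\label{main:fermion}
For $n\geq5$, the homomorphism $\OO(n)\to\Q(\Fer(n))$ is the third Postnikov truncation. Consequently, a Euclidean vector bundle $V$ of rank $n$ over a CW complex admits a string structure if and only if the bundle of nets $\Fer(V)$ is trivial, and the space of trivializations of $\Fer(V)$ is weakly equivalent to the space of string structures on $V$.
\end{maintheorem}

The proof of Theorem~\ref{main:homotopy} uses the two subgroups of automorphisms supported on a left or on a right half-line. Both are contractible. The difficulty is to factor an automorphism into a left and a right part, continuously in parameters. On a spin chain this is done with a tensor factorization into two halves, but the half-line algebras of a conformal net are of type III. We fold the line at the origin instead, so that the split property provides a tensor factorization into an inner and an outer part. We then try to act by $\alpha$ on the left outer half and by the identity on the right outer half. This prescription extends to the whole outer tensor factor when $\alpha$ acts trivially on $\C$, and a type I argument fills in the inner factor. Conversely, we realize every braided autoequivalence using a periodic array of Azumaya algebras.

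The closest earlier results are the description of string structures by invertible defects announced in \cite{DH1}, and the computation by Jones, Sopenko and Thorngren \cite{JST} of the algebraic K-theory of invertible nets. Section~\ref{sec:comparison} discusses both, and records the ideas that we borrow from the theory of quantum cellular automata.

\section{Conformal nets and their automorphisms}

This section fixes the facts about conformal nets that we use and introduces the group $\Q(\A)$. In Section~\ref{sec:sectors} we show that intertwiners between sectors can be chosen continuously.

\subsection{Completely rational nets}

A \emph{conformal net} is an irreducible, local, diffeomorphism covariant net of positive energy on $S^1$, acting on a separable Hilbert space $H$. It is \emph{completely rational} if it is split, strongly additive and of finite $\mu$-index \cite{KLM}. We fix such a net $\A$ and identify the complement of a point of $S^1$ with $\R$. An \emph{interval} is a bounded open interval $I\subset\R$, and $I^r$ is its open $r$-neighbourhood. We put
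\[
\A_t=\A(-t,t),\qquad \fA=\bigcup_{t>0}\A_t .
\]
Homomorphisms of operator algebras are unital $*$-homomorphisms that are normal on every von Neumann subalgebra. By Baire's theorem, a von Neumann algebra contained in the union of an increasing sequence of von Neumann algebras lies in one of them; we use this without comment.

The following facts are standard, see \cite{KLM}.

\begin{enumerate}
\item[(N1)] Each $\A(I)$ is a type III factor, $\fA''=B(H)$, and $\A(a,c)=\A(a,b)\vee\A(b,c)$. An operator that commutes with $\A(J)$ for all intervals $J$ disjoint from $I$ lies in $\A(I)$.

\item[(N2)] If $\overline I\subset J$, there is a type I factor $N$ with $\A(I)\subset N\subset\A(J)$.

\item[(N3)] Translations are implemented by a strongly continuous unitary group. A diffeomorphism supported in $I$ is implemented by a unitary in $\A(I)$.
\end{enumerate}

For a type I factor $N\subset\fA$ we write $N^c=N'\cap\fA$. Then $(N^c)'=N$, and $\fA=N\otimes N^c$ in the sense that $\A_t=N\otimes(N'\cap\A_t)$ for large $t$.

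An endomorphism $\rho$ of $\fA$ is \emph{localized in} $I$ if it is the identity on $\A(J)$ whenever $J\cap I=\emptyset$. By (N3) it is unitarily equivalent to an endomorphism localized in any other interval. We write $\Hom(\rho,\sigma)=\{T\mid T\rho(a)=\sigma(a)T\text{ for all }a\in\fA\}$. If $\rho$ and $\sigma$ are localized in $I$, then by (N1) this space consists of the elements of $\A(I)$ that intertwine $\rho$ and $\sigma$ on $\A(I)$. Endomorphisms localized in disjoint intervals commute.

\begin{enumerate}
\item[(N4)] The localized endomorphisms of finite dimension form a unitary modular tensor category $\C$ under composition. Its invertible objects are the localized automorphisms. Its braiding is determined by naturality and by being $1$ when the first endomorphism is localized to the left of the second.
\end{enumerate}

We also need the structure of the two-interval inclusion \cite[Thms.~9, 33 and App.~A]{KLM}. For $0<s<t$ let
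\[
E(s,t)=\A(-t,-s)\vee\A(s,t)\cong\A(-t,-s)\otimes\A(s,t).
\]

\begin{enumerate}
\item[(N5)] Let $\rho_0=\id,\rho_1,\dots,\rho_m$ represent the simple objects of $\C$ and be localized in $(-t,-s)$. Let $\sigma_i$ be a conjugate of $\rho_i$ localized in $(s,t)$, and let $R_i\in\Hom(\id,\rho_i\sigma_i)$ be an isometry, with $\sigma_0=\id$ and $R_0=1$. Then $R_i\in\A_s'\cap\A_t$. Every element of $\A_s'\cap\A_t$ is uniquely of the form $\sum_i a_iR_i$ with $a_i\in E(s,t)$, and the coefficients $a_i$ depend normally on the element.
\end{enumerate}

\subsection{Locality preserving automorphisms}\label{sec:group}

\begin{definition}
An automorphism $\alpha$ of $\fA$ has \emph{spread} $r$ if $\alpha(\A(I))\subseteq\A(I^r)$ for all $I$. Let $\Q_r$ be the set of these automorphisms, with the topology of pointwise strong convergence. We give $\Q=\Q(\A)=\bigcup_r\Q_r$ the colimit topology.
\end{definition}

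We work in compactly generated spaces, and topological groups are meant in that category.

\begin{lemma}\label{lem:continuity}
Let $F$ be a type I factor, $X$ a space, and $\pi_x:F\to B(H)$ homomorphisms indexed by $x\in X$. Suppose that $x\mapsto\pi_x(e)$ is strongly continuous for all $e$ in a system of matrix units. Then $x\mapsto\omega\circ\pi_x$ is norm continuous for every normal functional $\omega$, and $x\mapsto\pi_x(a_x)$ is strongly continuous for every bounded, strongly continuous map $x\mapsto a_x\in F$.
\end{lemma}

\begin{proof}
We may assume that $\omega$ is a state. The density matrices of $\omega\circ\pi_x$ have trace one and continuous entries, so they are continuous in trace norm. Hence $\pi_x(a)$ and $\pi_x(a^*a)$ are weakly continuous for each $a$, which makes $\pi_x(a)$ strongly continuous. Finally, with $b=a_x-a_y$,
\[
\omega(\pi_x(b^*b))\leq\|\omega\pi_x-\omega\pi_y\|\,\|b\|^2+\omega(\pi_y(b^*b)),
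\]
and this tends to zero as $x\to y$.
\end{proof}

By (N2) the lemma applies to automorphisms of $\fA$. In particular each $\Q_r$ is metrizable. It is closed in $\Q_{r'}$ for $r'\geq r$, so every compact subset of $\Q$ lies in some $\Q_r$.

\begin{lemma}
$\Q$ is a topological group, and inversion preserves $\Q_r$.
\end{lemma}

\begin{proof}
Let $\alpha\in\Q_r$ and $a\in\A(I)$. If $J$ is disjoint from $I^r$, then $a$ commutes with $\alpha(\A(J))$. So $\alpha^{-1}(a)\in\A(I^r)$ by (N1). Composition is continuous by Lemma~\ref{lem:continuity}. Let $\alpha_n\to\alpha$ in $\Q_r$, let $\omega$ be a normal functional, and choose a normal functional $\varphi$ that agrees with $\omega\alpha^{-1}$ on $\A(I^{2r})$. Then
\[
\omega(\alpha_n^{-1}(a))-\omega(\alpha^{-1}(a))=(\varphi\alpha-\varphi\alpha_n)(\alpha_n^{-1}(a))
\]
tends to zero by Lemma~\ref{lem:continuity}. Applying this to $a$ and $a^*a$ gives strong convergence.
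\end{proof}

Let $\Q_r^+$ consist of the $\alpha\in\Q_r$ that are the identity on $\A(I)$ for all $I\subset(-\infty,-r)$. Define $\Q_r^-$ in the same way using $(r,\infty)$. We put
\[
\Q^\pm=\bigcup_r\Q_r^\pm,\qquad \Q^c=\bigcup_r(\Q_r^-\cap\Q_r^+),\qquad \cU=\bigcup_r\U(\A_r),
\]
each with its own colimit topology, where the unitary groups carry the strong topology. The groups $\Q^\pm$ are normal in $\Q$, and $\Q^c$ is the group of localized automorphisms.

A \emph{family} in any of these groups is a continuous map from a compact, finite-dimensional, metrizable space $X$; it takes values in one stage of the colimit. A \emph{family of operators} is a bounded, strongly continuous map $X\to\A_t$. A \emph{family of homomorphisms} is pointwise strongly continuous. A statement holds \emph{near} $y\in X$ if it holds on a compact neighbourhood of $y$.

\begin{lemma}\label{lem:contractible}
The groups $\Q^+$, $\Q^-$ and $\cU$ are weakly contractible.
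\end{lemma}

\begin{proof}
Let $\tau_t$ be translation by $t\geq0$. For $\alpha\in\Q_r^+$, the automorphism $\tau_t\alpha\tau_{-t}$ lies in $\Q_r^+$ and is the identity to the left of $t-r$. So $(t,\alpha)\mapsto\tau_t\alpha\tau_{-t}$ extends continuously to $t=\infty$ with value $\id$. The case of $\Q^-$ is symmetric. The inclusion $\U(\A_r)\to\U(\A_{r+1})$ factors through the unitary group of an infinite type I factor, which is contractible in the strong topology \cite{DD}.
\end{proof}

\begin{lemma}\label{lem:fibration}
Let $f:\Gamma\to\Gamma'$ be a homomorphism of topological groups. Suppose that every family $g_x$ in $\Gamma'$ with $g_y=1$ lifts to $\Gamma$ near $y$. Then the image of $f$ is a union of path components, and $f$ is a Serre fibration.
\end{lemma}

\begin{proof}
Let $g_x$ be a family parametrized by a cube, and apply the hypothesis to $g_y^{-1}g_x$ for each $y$. This shows that the coset $g_xf(\Gamma)$ is constant, and that the pullback of $f$ to the cube is either empty or a locally trivial principal $\ker(f)$-bundle.
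\end{proof}

\subsection{Families of sectors}\label{sec:sectors}

\begin{proposition}\label{prop:intertwiners}
Let $\rho_x$ be a family of simple objects of $\C$, localized in a common interval. Near any $y$ there is a family of unitaries $v_x\in\Hom(\rho_y,\rho_x)$ with $v_y=1$.
\end{proposition}

\begin{proof}
Let the interval be $(-s,s)$. Choose isometries $R_i$ as in (N5), and a type I factor $N$ with $\A_s\subset N\subset\fA$ and matrix units $e_{kl}$. For $\tau\in\C$ localized in $(-s,s)$ put
\[
h(\tau)=\sum_i(\tau(R_i)-R_i)^*(\tau(R_i)-R_i).
\]
Since $\tau$ commutes with the endomorphisms $\rho_i\sigma_i$ of (N5), we have $R_i^*\tau(R_i)\in\Hom(\tau,\tau)$. This element is natural in $\tau$, because $R_i$ commutes with $\A_s$. So $h(\tau)$ acts on each simple summand of $\tau$ by a scalar that depends only on the isomorphism class of the summand.

This scalar vanishes only for the class of $\id$. Indeed, if $\tau$ is simple and $h(\tau)=0$, then $\tau$ fixes every $R_i$, and by (N5) it fixes $\A_s'\cap\fA\supset N^c$. Thus $\tau$ restricts to an endomorphism of the type I factor $N$. Such an endomorphism is intertwined with the identity by an isometry in $N$, and this isometry lies in $\Hom(\id,\tau)$.

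As there are finitely many classes, there is a polynomial $f$, independent of $\tau$, such that $p(\tau)=f(h(\tau))$ equals $\sum_jt_jt_j^*$ for an orthonormal basis $(t_j)$ of $\Hom(\id,\tau)$. For $a\in N$ define
\[
\Pi_\tau(a)=\sum_kp(\tau)\tau(e_{k1})\,a\,e_{1k}=\sum_jt_j\Bigl(\sum_ke_{k1}\,t_j^*a\,e_{1k}\Bigr).
\]
The bracket is a scalar, because $t_j^*a\in N$. So $\Pi_\tau(a)\in\Hom(\id,\tau)$, and $\Pi_\tau(a)=a$ if $a\in\Hom(\id,\tau)$. The first sum has norm at most $\|a\|$ and reduces to a single term on each subspace $e_{kk}H$. Hence $\Pi_\tau(a)$ is strongly continuous when $\tau$ varies in a family.

Now let $\rho=\rho_y$. Choose a conjugate $\bar\rho$ localized in $(-s,s)$, with $\eta\in\Hom(\id,\bar\rho\rho)$ and $\bar\eta\in\Hom(\id,\rho\bar\rho)$ such that $\bar\eta^*\rho(\eta)=1$. Then
\[
v_x'=\bar\eta^*\rho\bigl(\Pi_{\bar\rho\rho_x}(\eta)\bigr)\in\Hom(\rho,\rho_x)
\]
is a family of operators with $v_y'=1$. Each $v'_x$ is a multiple of a unitary, so $\|v_x'\|$ is continuous. We put $v_x=v_x'/\|v_x'\|$ near $y$.
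\end{proof}

\begin{corollary}\label{cor:Qc}
We have $\pi_0\Q^c=\Inv(\C)$. The map $\Ad:\cU\to\Q^c$ is a Serre fibration onto the identity component, with fibre $\U(1)$. In particular this component is a $K(\Z,2)$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:intertwiners}, Lemma~\ref{lem:fibration} applies to $\Ad$. Its cokernel is $\Inv(\C)$ by (N4), and $\cU$ is weakly contractible.
\end{proof}

An element $\alpha\in\Q$ acts on $\C$ by the strict monoidal functor
\[
\alpha_*\rho=\alpha\rho\alpha^{-1},\qquad\alpha_*T=\alpha(T).
\]
This functor preserves the order of distant localization intervals, so it is braided. We obtain a homomorphism $\Q\to\Autbr(\C)$.

A \emph{trivialization} of $\alpha$ is a unitary monoidal natural isomorphism $\id\to\alpha_*$. For any choice of representatives $\rho_i$ of the simple objects, it amounts to unitaries $v_i\in\Hom(\rho_i,\alpha_*\rho_i)$, with $v_0=1$, such that
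\begin{equation}\label{eq:monoidal}
v_i\,\rho_i(v_j)\,T=\alpha(T)\,v_k\qquad\text{for all }T\in\Hom(\rho_k,\rho_i\rho_j).
\end{equation}
Invertible solutions of \eqref{eq:monoidal} become unitary solutions upon division by their norms. So $\alpha$ has a trivialization if and only if its class in $\Autbr(\C)$ is trivial. A family of trivializations is one for which the $v_i$ are families of operators; this does not depend on the representatives.

\begin{lemma}\label{lem:rigidity}
Let $\alpha_x$ be a family in $\Q$. Every trivialization of $\alpha_y$ extends to a family of trivializations near $y$. In particular the class of $\alpha_x$ in $\Autbr(\C)$ is locally constant.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:intertwiners}, the given unitaries extend near $y$ to families of unitaries $v_{i,x}\in\Hom(\rho_i,\alpha_{x*}\rho_i)$. The maps
\[
J_x(T)=\bigl(v_{i,x}\rho_i(v_{j,x})\bigr)^*\alpha_x(T)\,v_{k,x}
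\]
are unitary operators on the finite-dimensional spaces $\Hom(\rho_k,\rho_i\rho_j)$. They define a monoidal structure on the identity functor of $\C$, which is continuous in $x$ and satisfies $J_y=1$.

The unitary monoidal structures on the identity functor form a closed subgroup of $\prod_{i,j,k}\U(\Hom(\rho_k,\rho_i\rho_j))$. Those isomorphic to the trivial one form the image of a torus under $z\mapsto(z_iz_jz_k^{-1})$. This image has finite index, since there are only finitely many tensor functors $\C\to\C$ up to isomorphism \cite[Thm.~2.31]{ENO1}. It is therefore open. A surjection of tori has local sections, so near $y$ we can write $J_x=(z_iz_jz_k^{-1})$ with $z$ continuous in $x$ and $z=1$ at $y$. The unitaries $z_iv_{i,x}$ satisfy \eqref{eq:monoidal}. The last statement follows by considering $\alpha_y^{-1}\alpha_x$.
\end{proof}

\section{The homotopy groups of the automorphism group}

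Here we prove Theorem~\ref{main:homotopy}. Sections~\ref{sec:typeI} and~\ref{sec:cutting} show that an automorphism with a trivialization can be cut into a left and a right part. Section~\ref{sec:azumaya} realizes all braided autoequivalences, and Section~\ref{sec:computation} combines the two results.

\subsection{Filling in a type I factor}\label{sec:typeI}

The next lemma is a version of the support algebra argument of \cite{GNVW} for infinite-dimensional algebras and with parameters.

\begin{lemma}\label{lem:filling}
Let $N\subset N_1$ and $P\subset P_1$ be infinite type I factors in $\fA$. Let $\gamma_x:N^c\to\fA$ be a family of injective homomorphisms such that
\[
\gamma_x(N_1^c)\subseteq P^c\subseteq\gamma_x(N^c),\qquad\gamma_x(N'\cap N_1)\subseteq P_1,
\]
and such that $\gamma_x(N^c)'\cap P$ is infinite-dimensional. Then, near any $y$, the $\gamma_x$ extend to a family of automorphisms $\beta_x$ of $\fA$ with $\beta_x(N)\subseteq P$.
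\end{lemma}

\begin{proof}
Put $L=N'\cap N_1$ and $W=P'\cap P_1$. These are type I factors, with $N^c=L\otimes N_1^c$ and $P_1=P\otimes W$.

\emph{Step 1: a single $x$.} The von Neumann algebra $\gamma_x(L)\vee W$ lies between $W$ and $P\otimes W$, so it equals $K_x\otimes W$ for some $K_x\subseteq P$. We claim that
\begin{equation}\label{eq:range}
\gamma_x(N^c)=K_x\otimes P^c.
\end{equation}
The right side contains $\gamma_x(L)$ and $\gamma_x(N_1^c)$, and hence the left side. The left side contains $\gamma_x(L)$ and $P^c\supset W$, and hence the right side.

The centre of $K_x$ is central in $\gamma_x(N^c)$, so $K_x$ is a factor. Moreover, $K_x$ lies in $\gamma_x(N^c)$ and commutes with $\gamma_x(N_1^c)$, so
\[
K_x\subseteq\gamma_x(L)\subseteq K_x\otimes W.
\]
Slicing with a faithful normal state of $W$ gives a faithful normal conditional expectation of the type I factor $\gamma_x(L)$ onto $K_x$. Hence $K_x$ is of type I \cite{To}. It follows that $\gamma_x(L)=K_x\otimes S_x$ for a type I factor $S_x\subseteq W$.

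By \eqref{eq:range} and the last hypothesis, $M_x=K_x'\cap P$ is an infinite type I factor, and $\fA=M_x\otimes\gamma_x(N^c)$. Any isomorphism $\theta_x:N\to M_x$ therefore gives an automorphism $\beta_x=\theta_x\otimes\gamma_x$. By Lemma~\ref{lem:continuity} it remains to choose the $\theta_x$ as a family.

\emph{Step 2: a family of minimal projections $p_x\in K_x$.} Choose normal states $\varphi$ of $P$ and $\omega$ of $W$ that are pure on $K_y$ and on $S_y$. By Lemma~\ref{lem:continuity}, the density matrix of the state $(\varphi\otimes\omega)\circ\gamma_x$ of $L$ is continuous in trace norm. At $y$ it has rank one. Near $y$ it thus has exactly one eigenvalue greater than $1/2$, with a norm continuous eigenprojection $e_x\in L$ of rank one.

On $K_x\otimes S_x$ the state $\varphi\otimes\omega$ is a product state. Hence $\gamma_x(e_x)=p_x\otimes q_x$ for minimal projections $p_x\in K_x$ and $q_x\in S_x$ with $\omega(q_x)>1/2$. The operator
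\[
(\id\otimes\omega)(\gamma_x(e_x))=\omega(q_x)\,p_x
\]
is strongly continuous in $x$. Applying a continuous function that is $0$ at $0$ and $1$ on $[1/2,1]$ shows that $p_x$ is strongly continuous.

\emph{Step 3: the isomorphisms $\theta_x$.} Write $N=B(H_N)$ and $P=B(H_P)$. The algebra $M_x$ acts on $p_xH_P$ as the algebra of all bounded operators. So the spaces $p_xH_P$ form a separable continuous field of infinite-dimensional Hilbert spaces. Over a finite-dimensional compact base such a field is trivial \cite{DD}. Thus there are strongly continuous isometries $w_x:H_N\to H_P$ with range $p_xH_P$. We define $\theta_x:N\to M_x$ by $\theta_x(n)w_x=w_xn$.

To prove continuity at a point $z$, let $k\in K_z$ and put $k_x=(\id\otimes\omega)(\gamma_x\gamma_z^{-1}(k))$. This is a family of operators with $k_x\in K_x$ and $k_z=k$. For $\xi\in H_N$,
\[
\theta_x(n)\,k_xw_x\xi=k_xw_xn\xi .
\]
The vectors $kw_z\xi$ are total in $H_P$, and $\|\theta_x(n)\|=\|n\|$. Hence $\theta_x(n)\to\theta_z(n)$ strongly as $x\to z$.
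\end{proof}

\subsection{Cutting automorphisms}\label{sec:cutting}

\begin{proposition}\label{prop:cutting}
Let $\alpha_x$ be a family in $\Q$ with a family of trivializations. Then near any point $\alpha_x=\beta_x^-\beta_x^+$ for families $\beta_x^\pm$ in $\Q^\pm$.
\end{proposition}

\begin{proof}
Let all $\alpha_x$ have spread $r>0$. We omit $x$ where possible. Choose the data of (N5) with $\rho_i$ localized in $(-11r,-10r)$ and $\sigma_i$ in $(10r,11r)$, and write $\lambda_i=\rho_i\sigma_i$. The trivialization consists of unitaries $v_i\in\A(-12r,-9r)$. For $0<s\leq10r$ put $\fE_s=\bigcup_tE(s,t)$ and $\fB_s=\A_s'\cap\fA$. By (N5),
\[
\fB_s=\bigoplus_i\fE_sR_i .
\]

\emph{Step 1: the two outer half-lines.} Let $\hat\alpha:\fE_{2r}\to\fE_r$ be the homomorphism that is $\alpha$ on the left half-line and the identity on the right one. To see that it exists, enclose $\A(-t,-2r)$ and $\A(2r,t)$ in type I factors $F_-\subset\A(-t-1,-r)$ and $F_+\subset\A(r,t+1)$. Then $\alpha(F_-)$ commutes with $F_+$, so $\alpha\otimes\id$ is defined and injective on $F_-\otimes F_+$. By Lemma~\ref{lem:continuity}, the $\hat\alpha_x$ form a family. For $s\geq2r$ we have $\fE_{s+r}\subseteq\hat\alpha(\fE_s)\subseteq\fE_{s-r}$. Checking on each half-line separately gives
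\begin{equation}\label{eq:covariance}
\hat\alpha(\lambda_i(a))\,v_i=v_i\,\lambda_i(\hat\alpha(a))\qquad(a\in\fE_{2r}).
\end{equation}

\emph{Step 2: extension to the whole outer algebra.} Define an injective linear map
\[
\gamma:\fB_{2r}\to\fB_r,\qquad\gamma\Bigl(\sum_ia_iR_i\Bigr)=\sum_i\hat\alpha(a_i)\,v_iR_i .
\]
We show that it is a homomorphism. The product and the involution of $\fB_{2r}$ are determined by the relations
\[
R_ia=\lambda_i(a)R_i,\qquad R_iR_j=\sum_kC_{ij}^kR_k,\qquad R_i^*=\sum_kD_{ik}R_k,
\]
where $C_{ij}^k,D_{ik}\in E(10r,11r)$. By uniqueness of the coefficients in (N5), $C_{ij}^k$ intertwines $\lambda_k$ with $\lambda_i\lambda_j$ on $E(10r,11r)$, and $D_{ik}^*$ intertwines $\id$ with $\lambda_k\lambda_i$. Hence
\[
C_{ij}^k\in\Hom(\rho_k,\rho_i\rho_j)\otimes\Hom(\sigma_k,\sigma_i\sigma_j),\qquad
D_{ik}^*\in\Hom(\id,\rho_k\rho_i)\otimes\Hom(\id,\sigma_k\sigma_i).
\]
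The first relation is preserved by \eqref{eq:covariance}. For the other two, \eqref{eq:monoidal} gives
\begin{align*}
\gamma(R_i)\gamma(R_j)&=\sum_kv_i\rho_i(v_j)C_{ij}^kR_k=\sum_k\hat\alpha(C_{ij}^k)v_kR_k=\gamma(R_iR_j),\\
\gamma(R_i)^*&=\sum_kD_{ik}\rho_k(v_i^*)R_k=\sum_k\hat\alpha(D_{ik})v_kR_k=\gamma(R_i^*).
\end{align*}
Normality follows from (N5), and the $\gamma_x$ form a family. Since $v_i\in\fE_{9r}$,
\begin{equation}\label{eq:sandwich}
\fB_{s+r}\subseteq\gamma(\fB_s)\subseteq\fB_{s-r}\qquad\text{for }2r\leq s\leq8r.
\end{equation}
Moreover, $\gamma(\A_{2r}'\cap\A_{11r})\subseteq\A_{12r}$.

\emph{Step 3: the inner part.} Choose type I factors in $\fA$ with
\[
\A_{2r}\subset N\subset\A_{3r},\quad\A_{4r}\subset P\subset\A_{5r},\quad\A_{6r}\subset N_1\subset\A_{7r},\quad\A_{12r}\subset P_1 .
\]
By \eqref{eq:sandwich},
\[
\gamma(N_1^c)\subseteq\fB_{5r}\subseteq P^c\subseteq\fB_{4r}\subseteq\gamma(N^c)\subseteq\fB_r .
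\]
In particular $\gamma(N^c)'\cap P$ contains $\A_r$. Also $\gamma(N'\cap N_1)\subseteq P_1$. By Lemma~\ref{lem:filling}, near any point the restrictions $\gamma_x|_{N^c}$ extend to a family of automorphisms $\beta_x^-$.

The automorphism $\beta_x^-$ equals $\alpha_x$ to the left of $-3r$, is the identity to the right of $3r$, and maps $\A_{11r}$ into $\A_{12r}$. By (N1) it lies in $\Q^-_{15r}$. Finally $\beta_x^+=(\beta_x^-)^{-1}\alpha_x$ is the identity to the left of $-3r$, so it lies in $\Q^+_{16r}$.
\end{proof}

\subsection{Automorphisms from Azumaya algebras}\label{sec:azumaya}

We recall some facts from \cite[Chs.~3 and 4]{BKLR}. A Q-system $\Theta=(\theta,w,m)$ in $\C$, localized in $I$, defines an extension $\iota:\A(I)\to D=\A(I)V$ of von Neumann algebras, with relations
\[
Va=\theta(a)V,\qquad V^2=mV,\qquad V^*=w^*m^*V,\qquad w^*V=1.
\]
For $\lambda\in\C$, the Q-system $\bar\lambda\lambda$ gives the extension $\lambda:\A(I)\to\A(I)$. The $\Theta$-modules correspond to the homomorphisms $\kappa:\A(I)\to D$ contained in some $\iota\rho$ with $\rho\in\C$, and the internal endomorphism algebra of $\kappa$ is $\bar\kappa\kappa$. The monoidal category ${}_\Theta\C_\Theta$ of bimodules is equivalent to the category of endomorphisms of $D$ contained in some $\iota\rho\bar\iota$.

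The braiding and its inverse give two monoidal induction functors $\Ind^\pm:\C\to{}_\Theta\C_\Theta$. If $\rho$ is localized in $I$ on one side of $\theta$, then $\rho$ has an extension to $D$ that fixes $V$. This extension is $\Ind^+\rho$ or $\Ind^-\rho$, according to the side.

The algebra $\Theta$ is \emph{Azumaya} if both induction functors are equivalences. Morita classes of Azumaya algebras form a group under the braided tensor product. As $\C$ is modular, $\Theta\mapsto(\Ind^-)^{-1}\Ind^+$ is a bijection from this group onto $\Autbr(\C)$ \cite{ENO2,DN}. Each class contains a connected separable algebra, and such an algebra is isomorphic to a Q-system \cite{GYZ}.

\begin{proposition}\label{prop:surjective}
The homomorphism $\Q\to\Autbr(\C)$ is surjective.
\end{proposition}

\begin{proof}
Let $\Theta$ be an Azumaya algebra. For $n\in\Z$ choose a connected Q-system $\Theta_n$ localized in $(n+\frac13,n+\frac23)$, in the class of $\Theta$ for even $n$ and in the inverse class for odd $n$. Since the intervals are disjoint, the composite $\Theta_n\Theta_{n+1}$ is a Q-system. It is the braided tensor product for one of the two braidings, the same one for all $n$. Both braidings are modular and have the same autoequivalences, so we may use this one to form inverses. Then each $\Theta_n\Theta_{n+1}$ is Morita trivial.

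For integers $k<l$ let $D(k,l)$ be the extension of $\A(k,l)$ by $\Theta_k\cdots\Theta_{l-1}$. It is generated by $\A(k,l)$ and commuting elements $V_k,\dots,V_{l-1}$. Let $\fD$ be the union of the $D(k,l)$.

Put $I_n=(n+\frac13,n+\frac53)$, and let $\iota:\A(I_n)\to\A(I_n)V_nV_{n+1}$ be the extension by $\Theta_n\Theta_{n+1}$. By Morita triviality the larger algebra is a factor, and there is a module $\kappa_n$ with $\bar\kappa_n\kappa_n\cong\id$. So $\kappa_n$ is an isomorphism. Then $\lambda_n=\kappa_n^{-1}\iota$ is an object of $\C$ localized in $I_n$, and $\kappa_n$ identifies $\Theta_n\Theta_{n+1}$ with $\bar\lambda_n\lambda_n$.

The intervals $I_n$ with $n$ even are disjoint, and the Q-system of a product of disjointly localized endomorphisms is the product of their Q-systems. Hence the maps $\kappa_n^{-1}$ with $n$ even combine to an isomorphism
\[
\Phi:\fD\to\fA,\qquad\Phi|_\fA=\prod_{n\text{ even}}\lambda_n,\qquad\Phi(V_n),\Phi(V_{n+1})\in\A(I_n)\ \text{ for even }n,
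\]
which maps $D(k,l)$ onto $\A(k,l)$ for even $k,l$. Using the odd $n$ we obtain a second isomorphism $\Psi:\fD\to\fA$ with the analogous properties. The automorphism $\alpha=\Psi\Phi^{-1}$ maps $\A(k,l)$ into $\A(k-1,l+1)$ for even $k,l$, so $\alpha\in\Q$.

We compute $\alpha_*$. Let $\C_j\subset\C$ be the full subcategory of objects localized in $(j-\frac13,j+\frac13)$; it is equivalent to $\C$. For $\rho\in\C_0$ put $\tilde\rho=\Phi^{-1}\rho\Phi$, and for $\sigma\in\C_1$ put $\tilde\sigma=\Psi^{-1}\sigma\Psi$. The interval of $\rho$ is disjoint from all $I_n$ with $n$ even, so $\tilde\rho$ extends $\rho$ and fixes every $V_n$, and $\Phi$ fixes the morphisms of $\C_0$. The same holds for $\tilde\sigma$, $\Psi$ and $\C_1$.

Let $I=(-\frac13,\frac43)$ and $D_0=\A(I)V_0$. The endomorphisms $\rho$ and $\sigma$ lie on opposite sides of $\Theta_0$, so on $D_0$ the assignments $\rho\mapsto\tilde\rho$ and $\sigma\mapsto\tilde\sigma$ are the two induction functors. Let $\phi:\C_0\to\C_1$ be the monoidal equivalence that relates them. It represents the autoequivalence associated with $\Theta$, or its inverse. By definition there are invertible $u_\rho\in D_0$, natural and monoidal in $\rho$, with
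\[
u_\rho\,\tilde\rho(d)=\widetilde{\phi\rho}(d)\,u_\rho\qquad(d\in D_0).
\]
This equation also holds for $d=V_n$ with $n\neq0$, and for $d\in\A(J)$ with $J\cap I=\emptyset$, because these elements commute with $D_0$ and are fixed by both endomorphisms. By (N1) it holds on all of $\fD$. Since $\alpha_*\rho=\Psi\tilde\rho\Psi^{-1}$, the elements $\Psi(u_\rho)$ form a monoidal natural isomorphism $\alpha_*|_{\C_0}\to\phi$. As $\Theta$ varies, $\phi$ runs through all of $\Autbr(\C)$.
\end{proof}

\subsection{Computation of the homotopy groups}\label{sec:computation}

Let $\Q^+$ act on $\Q^-$ by conjugation, and consider the homomorphism
\[
\mu:\Q^-\rtimes\Q^+\to\Q,\qquad(\beta^-,\beta^+)\mapsto\beta^-\beta^+.
\]
Its kernel is identified with $\Q^c$ by $\zeta\mapsto(\zeta^{-1},\zeta)$.

\begin{theorem}\label{thm:homotopy}
The map $\mu$ is a Serre fibration onto the identity component of $\Q$, and this component is the kernel of $\Q\to\Autbr(\C)$. We have $\pi_0\Q\cong\Autbr(\C)$, $\pi_1\Q\cong\Inv(\C)$ and $\pi_3\Q\cong\Z$, and all other homotopy groups vanish.
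\end{theorem}

\begin{proof}
By Lemma~\ref{lem:rigidity} and Proposition~\ref{prop:cutting}, every family with $\alpha_y=\id$ lifts along $\mu$ near $y$. By Lemmas~\ref{lem:fibration} and~\ref{lem:contractible}, $\mu$ is a Serre fibration with weakly contractible total space, and its image is the identity component.

This component lies in the kernel of $\Q\to\Autbr(\C)$ by Lemma~\ref{lem:rigidity}. Conversely, every element of the kernel has a trivialization, so it lies in the image of $\mu$ by Proposition~\ref{prop:cutting}. Together with Proposition~\ref{prop:surjective} this determines $\pi_0\Q$. For $j\geq1$ the long exact sequence gives $\pi_j\Q\cong\pi_{j-1}\Q^c$, and Corollary~\ref{cor:Qc} completes the proof.
\end{proof}

If $\A$ is holomorphic, then $\Q$ is a $K(\Z,3)$ and its classifying space is a $K(\Z,4)$. This proves Corollary~\ref{main:DD}.

\begin{proposition}\label{prop:groupoid}
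The assignment $\alpha\mapsto\alpha_*$ extends to an equivalence of 2-groups from the fundamental groupoid of $\Q$ to the 2-group of braided autoequivalences of $\C$ and their monoidal natural isomorphisms.
\end{proposition}

\begin{proof}
Two trivializations of an automorphism differ by an element of the finite group $\mathrm{Aut}_\otimes(\id_\C)$. So by Lemma~\ref{lem:rigidity}, the trivializations of a family form a covering space of the parameter space. Given a path $\alpha_t$, continue the trivialization $1$ of $\id$ along $\alpha_0^{-1}\alpha_t$. This yields an isomorphism $\alpha_{0*}\to\alpha_{1*}$ that depends only on the homotopy class of the path. By uniqueness of path lifting, it is compatible with concatenation and with pointwise products. We obtain a monoidal functor, which is bijective on $\pi_0$ by Theorem~\ref{thm:homotopy}.

The loop corresponding to $\zeta\in\Q^c$ has the form $\beta_t^-\beta_t^+$, with $\beta^\pm_0=\id$ and $(\beta_1^-,\beta_1^+)=(\zeta^{-1},\zeta)$. Choose the $\rho_i$ localized far to the left, and unitaries $w_i$ that transport them far to the right. Then $\beta_t^+$ fixes the $\rho_i$ and their intertwiners, and $\beta_t^-$ fixes the transported ones. Hence $v_{i,t}=\beta_t^-(w_i)^*w_i$ is a family of trivializations that starts at $1$. It ends at $\zeta^{-1}(w_i)^*w_i$, which is, up to inversion, the double braiding of $\zeta$ with $\rho_i$. For a modular category the double braiding is an isomorphism $\Inv(\C)\to\mathrm{Aut}_\otimes(\id_\C)$ \cite[Thm.~6.3]{GN}. So the functor is bijective on $\pi_1$.
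\end{proof}

\section{String groups and string structures}

We now apply Theorem~\ref{thm:homotopy} to loop groups, and then deduce the case of free fermions from that of the spin group.

\subsection{Loop group nets}\label{sec:loop}

Let $G$ be compact, simple and simply connected, with centre $Z$, and let $k\geq1$. The net $\A=\A_{G,k}$ is generated by the vacuum representation of the level $k$ central extension $\widetilde{LG}$. It is completely rational \cite{Te}, and its fusion rules are those of the affine Lie algebra at level $k$ \cite{Gui}.

Compactly supported smooth maps $\R\to G$ are loops. Every smooth map $f:\R\to G$ defines an automorphism $\alpha_f$ of spread $0$: on $\A(I)$ it is conjugation by a lift of any loop that agrees with $f$ on $I$. This does not depend on the loop, by disjoint commutativity \cite[Thm.~1.1]{LW}. The centre acts trivially in the vacuum representation, so constant maps give a continuous homomorphism $\overline G=G/Z\to\Q$.

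As in \cite{LW}, let $P_eG$ be the contractible group of smooth paths $\gamma:[0,\pi]\to G$ that start at $e$ and are flat at both end points. Extending $\gamma$ to $\R$ by constants gives a homomorphism
\[
P_eG\to\Q^+,\qquad\gamma\mapsto\alpha_\gamma .
\]
It is continuous. Indeed, for $t>\pi$ the restriction of $\alpha_\gamma$ to $\A_t$ is implemented by the loop that runs through $\gamma$, rests until time $t$, and then runs back.

\begin{theorem}\label{thm:loop}
The homomorphism $\overline G\to\Q(\A_{G,k})$ is multiplication by $\pm k$ on $\pi_3$. On $\pi_1$ it is injective, and it is bijective unless $(G,k)=(E_8,2)$. For $k=1$, the topological group $\overline G\times_\Q(\Q^-\rtimes\Q^+)$ is a 3-connected cover of $\overline G$.
\end{theorem}

\begin{proof}
End point evaluation $P_eG\to\overline G$ is a fibration with fibre $\Omega_ZG=\{\gamma\mid\gamma(\pi)\in Z\}$. The map
\[
P_eG\to\Q^-\rtimes\Q^+,\qquad\gamma\mapsto(\alpha_{\gamma(\pi)}\alpha_\gamma^{-1},\alpha_\gamma)
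\]
is a map from this fibration to $\mu$. Both total spaces are weakly contractible. So $\pi_j\overline G\to\pi_j\Q$ is identified with the map $\pi_{j-1}\Omega_ZG\to\pi_{j-1}\Q^c$ induced by $\gamma\mapsto\alpha_\gamma$.

The identity component of $\Omega_ZG$ is the group $\Omega_{(0,\pi)}G$ of closed paths. The pullback of $\cU\to\Q^c$ to this group is the level $k$ central extension. Its connecting map $\pi_2\Omega_{(0,\pi)}G\to\pi_1\U(1)$ is multiplication by $\pm k$ \cite[\S4.4]{PS}, whereas that of $\cU\to\Q^c$ is an isomorphism. This proves the statement on $\pi_3$.

On components we obtain the map $Z\to\Inv(\C)$ that twists the vacuum representation by a path from $e$ to $z$. This is the usual action of $Z$ on representations of level $k$, and it is free on the orbit of the vacuum \cite{TL}. The orbit contains all invertible objects, except for $E_8$ at level $2$ \cite{Fu}.

For $k=1$, the homomorphism is thus bijective on $\pi_1$, $\pi_2$ and $\pi_3$, and $\pi_j\Q=0$ for $j\geq4$. The fibre product with $\mu$ is its homotopy fibre, so the last claim follows from the long exact sequence.
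\end{proof}

\subsection{Free fermions}

For a Euclidean vector space $V$, let $\Fer(V)$ be the graded net on Fock space whose algebra on $I$ is generated by the Clifford algebra of $L^2(I,V)$. We write $\mathcal F=\Fer(n)=\Fer(\R^n)$ and assume $n\geq5$. The group $\OO(n)$ acts on $\mathcal F$, and $-1$ acts as the grading. The even part of $\mathcal F$ is the net $\A=\A_{\Spin(n),1}$. Its category $\C$ has the Ising fusion rules for odd $n$, and has four simple objects, all invertible, for even $n$ \cite{Bo}.

Let $\Q(\mathcal F)$ be the group of even automorphisms of $\bigcup_I\mathcal F(I)$ of finite spread, topologized as in Section~\ref{sec:group}. Fix an odd self-adjoint unitary $\psi\in\mathcal F(J)$. Then $\mathcal F(I)=\A(I)\oplus\A(I)\psi$ for $I\supseteq J$, and $\nu=\Ad\,\psi|_\fA$ is a non-trivial invertible object of $\C$. Let $\Q_\nu\subseteq\Q(\A)$ be the union of the components that fix the class of $\nu$.

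\begin{lemma}\label{lem:double}
Restriction to the even part is a surjective Serre fibration $\Q(\mathcal F)\to\Q_\nu$. Its kernel has order two and is generated by the grading.
\end{lemma}

\begin{proof}
The extensions $\tilde\alpha$ of $\alpha\in\Q_r(\A)$ are given by $\tilde\alpha(\psi)=v\psi$, where $v\in\Hom(\nu,\alpha_*\nu)$ is a unitary with $(v\psi)^2=1$. For any unitary $v$ in this space, $(v\psi)^2$ is central in $\fA$, hence a scalar. So there are exactly two extensions if $\alpha\in\Q_\nu$, and none otherwise.

An extension again has spread $r$. To see this, let $b\in\mathcal F(I)$ be odd and let $\psi'\in\mathcal F(I)$ be an odd unitary. The even element $\tilde\alpha(b)\psi'$ commutes with $\A(K)$ for all $K$ disjoint from $I^r$, so it lies in $\A(I^r)$.

Families in $\Q(\mathcal F)$ are therefore the same as families of pairs $(\alpha_x,v_x)$; in particular $\Q(\mathcal F)$ is a topological group. If $\alpha_y=\id$, Proposition~\ref{prop:intertwiners} provides $v_x$ near $y$, and we rescale it by a continuous square root to achieve $(v_x\psi)^2=1$. Now Lemma~\ref{lem:fibration} applies.
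\end{proof}

\begin{theorem}\label{thm:fermion}
For $n\geq5$, the homomorphism $\OO(n)\to\Q(\Fer(n))$ is bijective on $\pi_j$ for $j\leq3$, and $\pi_j\Q(\Fer(n))=0$ for $j\geq4$.
\end{theorem}

\begin{proof}
The homomorphism covers $\OO(n)/\{\pm1\}\to\Q_\nu$ and is bijective on the two-point fibres. By Lemma~\ref{lem:double} it suffices to prove both statements for this second map. The identity component of its source is the adjoint group of $\Spin(n)$. So Theorems~\ref{thm:homotopy} and~\ref{thm:loop} settle all degrees $j\geq1$.

For odd $n$ the source is connected, and an Ising category has no non-trivial autoequivalence \cite{Ta}. For even $n$ the source has two components. A braided autoequivalence of a pointed category is determined by its action on the simple objects \cite{JS}. One that fixes $\nu$ can at most exchange the remaining two non-trivial objects, so $\Q_\nu$ has at most two components. Conjugation by a reflection acts non-trivially on $Z(\Spin(n))\cong\pi_1\Q(\A)$. Hence a reflection does not lie in the identity component of $\Q(\A)$, and the map is bijective on $\pi_0$.
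\end{proof}

Let $V$ be a Euclidean vector bundle of rank $n$ over a CW complex $X$, with frame bundle $\mathrm{Fr}(V)$. The fibre of $\mathrm{Fr}(V)\times_{\OO(n)}\Q(\mathcal F)$ over $x$ is the space of locality preserving isomorphisms $\Fer(n)\to\Fer(V_x)$. A \emph{trivialization of} $\Fer(V)$ is a continuous section of this bundle. A \emph{string structure} is a lift of the classifying map of $V$ along the 4-connected cover $B\String(n)\to B\OO(n)$, taken to be a fibration.

\begin{corollary}\label{cor:string}
For $n\geq5$, the space of trivializations of $\Fer(V)$ is weakly equivalent to the space of string structures on $V$.
\end{corollary}

\begin{proof}
Trivializations are the lifts of the classifying map along the fibre bundle
\[
Y=E\OO(n)\times_{\OO(n)}\Q(\mathcal F)\longrightarrow B\OO(n).
\]
Its connecting maps $\pi_{j+1}B\OO(n)\to\pi_j\Q(\mathcal F)$ are, up to sign, induced by $\OO(n)\to\Q(\mathcal F)$. By Theorem~\ref{thm:fermion}, $Y$ is 4-connected and $\pi_jY\to\pi_jB\OO(n)$ is bijective for $j\geq5$. So $Y$ is a model for $B\String(n)$.
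\end{proof}

\section{Comparison with other constructions}\label{sec:comparison}

We close by relating the group $\Q(\A)$ to earlier models of the string group and to work on lattice systems.

\subsection{The Ludewig--Waldorf string 2-group}

The crossed module of \cite{LW} is $\widetilde{\Omega_{(0,\pi)}G}\to P_eG$, where a path acts by conjugation with a lift of its double. For every completely rational net there is a crossed module $\Ad:\cU\to\Q^+$, with the tautological action. For $\A=\A_{G,k}$, the vacuum representation and the map $\gamma\mapsto\alpha_\gamma$ form a strict homomorphism from the first crossed module to the second. Indeed, both actions are conjugation by a loop that agrees with $\gamma$ on $(0,\pi)$. This homomorphism is what the proof of Theorem~\ref{thm:loop} uses. Restricting each $\alpha_\gamma$ to the single factor $\A(0,\pi)$ gives an action of the kind considered in \cite{ST,KLW}.

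\subsection{Defects and the Picard 3-group}

The idea that the free fermion net detects string structures is due to Douglas and Henriques. They announce in \cite{DH1}, and sketch in the draft \cite{DH2}, that a string structure on $V$ is an invertible $\Fer(V)$-$\Fer(n)$-defect. Their argument also reduces to a connecting homomorphism on $\pi_3$. Corollary~\ref{cor:string} replaces defects by isomorphisms, and the 3-category by a single topological group. We do not use defects, and we do not prove a comparison between the two settings.

The classifying space of the Picard 3-group of a modular category has homotopy groups $\Autbr(\C)$, $\Inv(\C)$ and $\mathbb C^\times$ \cite{ENO2}. By Theorem~\ref{main:homotopy}, $B\Q(\A)$ has the same 2-type, and its remaining homotopy group is the one obtained by giving $\mathbb C^\times$ its usual topology. We expect the last Postnikov invariants to agree as well, but we have not proved this. For holomorphic nets, for free fermions, and for the identity component in the case of level one loop groups, our results determine the whole homotopy type.

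\subsection{Quantum cellular automata}

On a lattice, locality preserving automorphisms are called quantum cellular automata. Truncating them to a half-line in order to detect anomalies goes back to Else and Nayak \cite{EN}, and Kapustin and Xu \cite{KX} assemble such truncations into homotopy types. Spaces and spectra of quantum cellular automata with finite-dimensional sites are constructed in \cite{JY,Lu}. The action of locality preserving isomorphisms on categories of sectors is due to Jones \cite{Jo}. Step~2 in the proof of Proposition~\ref{prop:cutting} is analogous to the extension of dualities of fusion spin chains in \cite{JSW}, and the two groupings in the proof of Proposition~\ref{prop:surjective} follow the pattern of Kramers--Wannier duality.

Jones, Sopenko and Thorngren \cite{JST} allow infinite-dimensional local algebras and show that holomorphic nets are invertible. They compute the algebraic K-theory of the category of invertible nets in terms of groups of invertible phases, and find $\R/\Z$ in the top degree. That result is stable and treats the automorphisms as a discrete group. Theorem~\ref{main:homotopy} concerns the topological automorphism group of a single net, and it does not require the net to be invertible.

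\begin{thebibliography}{GNVW}
\small

\bibitem[BCSS]{BCSS} J.~Baez, A.~Crans, D.~Stevenson, U.~Schreiber, \emph{From loop groups to 2-groups}, Homology Homotopy Appl. 9 (2007).

\bibitem[BKLR]{BKLR} M.~Bischoff, Y.~Kawahigashi, R.~Longo, K.-H.~Rehren, \emph{Tensor categories and endomorphisms of von Neumann algebras}, SpringerBriefs Math. Phys. 3, 2015.

\bibitem[B\"o]{Bo} J.~B\"ockenhauer, \emph{An algebraic formulation of level one Wess--Zumino--Witten models}, Rev. Math. Phys. 8 (1996).

\bibitem[DN]{DN} A.~Davydov, D.~Nikshych, \emph{The Picard crossed module of a braided tensor category}, Algebra Number Theory 7 (2013).

\bibitem[DD]{DD} J.~Dixmier, A.~Douady, \emph{Champs continus d'espaces hilbertiens et de $C^*$-alg\`ebres}, Bull. Soc. Math. France 91 (1963).

\bibitem[DH1]{DH1} C.~Douglas, A.~Henriques, \emph{Topological modular forms and conformal nets}, arXiv:1103.4187.

\bibitem[DH2]{DH2} C.~Douglas, A.~Henriques, \emph{Geometric string structures}, draft, ncatlab.org/nlab/files/Tring.pdf.

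\bibitem[EN]{EN} D.~Else, C.~Nayak, \emph{Classifying symmetry-protected topological phases through the anomalous action of the symmetry on the edge}, Phys. Rev. B 90 (2014).

\bibitem[ENO1]{ENO1} P.~Etingof, D.~Nikshych, V.~Ostrik, \emph{On fusion categories}, Ann. of Math. 162 (2005).

\bibitem[ENO2]{ENO2} P.~Etingof, D.~Nikshych, V.~Ostrik, \emph{Fusion categories and homotopy theory}, Quantum Topol. 1 (2010).

\bibitem[Fu]{Fu} J.~Fuchs, \emph{Simple WZW currents}, Comm. Math. Phys. 136 (1991).

\bibitem[GN]{GN} S.~Gelaki, D.~Nikshych, \emph{Nilpotent fusion categories}, Adv. Math. 217 (2008).

\bibitem[GYZ]{GYZ} L.~Giorgetti, W.~Yuan, X.~Zhao, \emph{Separable algebras in multitensor $C^*$-categories are unitarizable}, AIMS Math. 9 (2024).

\bibitem[GNVW]{GNVW} D.~Gross, V.~Nesme, H.~Vogts, R.~Werner, \emph{Index theory of one dimensional quantum walks and cellular automata}, Comm. Math. Phys. 310 (2012).

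\bibitem[Gu]{Gui} B.~Gui, \emph{Unbounded field operators in categorical extensions of conformal nets}, arXiv:2010.03095.

\bibitem[JY]{JY} M.~Ji, B.~Yang, \emph{Quantum cellular automata: the group, the space, and the spectrum}, arXiv:2602.16572.

\bibitem[Jo]{Jo} C.~Jones, \emph{DHR bimodules of quasi-local algebras and symmetric quantum cellular automata}, arXiv:2304.00068.

\bibitem[JSW]{JSW} C.~Jones, K.~Schatz, D.~Williamson, \emph{Quantum cellular automata and categorical dualities of spin chains}, arXiv:2410.08884.

\bibitem[JST]{JST} C.~Jones, N.~Sopenko, R.~Thorngren, \emph{Quantum cellular automata and invertible phases of matter}, arXiv:2608.26456.

\bibitem[JS]{JS} A.~Joyal, R.~Street, \emph{Braided tensor categories}, Adv. Math. 102 (1993).

\bibitem[KX]{KX} A.~Kapustin, S.~Xu, \emph{Anomalies, higher symmetries, and homotopy theory I}, arXiv:2610.19004.

\bibitem[KLM]{KLM} Y.~Kawahigashi, R.~Longo, M.~M\"uger, \emph{Multi-interval subfactors and modularity of representations in conformal field theory}, Comm. Math. Phys. 219 (2001).

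\bibitem[KLW]{KLW} P.~Kristel, M.~Ludewig, K.~Waldorf, \emph{A representation of the string 2-group}, arXiv:2308.05139.

\bibitem[Lu]{Lu} M.~Ludewig, \emph{Quantum cellular automata are a coarse homology theory}, arXiv:2603.10501.

\bibitem[LW]{LW} M.~Ludewig, K.~Waldorf, \emph{Lie 2-groups from loop group extensions}, arXiv preprint, March 2023.

\bibitem[PS]{PS} A.~Pressley, G.~Segal, \emph{Loop groups}, Oxford University Press, 1986.

\bibitem[ST]{ST} S.~Stolz, P.~Teichner, \emph{What is an elliptic object?}, in: Topology, geometry and quantum field theory, Cambridge University Press, 2004.

\bibitem[Ta]{Ta} D.~Tambara, \emph{Representations of tensor categories with fusion rules of self-duality for abelian groups}, Israel J. Math. 118 (2000).

\bibitem[Te]{Te} J.~Tener, \emph{Fusion and positivity in chiral conformal field theory}, Geom. Funct. Anal. 34 (2024).

\bibitem[TL]{TL} V.~Toledano Laredo, \emph{Positive energy representations of the loop groups of non-simply connected Lie groups}, Comm. Math. Phys. 207 (1999).

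\bibitem[To]{To} J.~Tomiyama, \emph{On the projection of norm one in $W^*$-algebras III}, T\^ohoku Math. J. 11 (1959).

\end{thebibliography}

\end{document}
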